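\documentclass[twoside]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand\C{{\mathbb C}}
\newcommand\Q{{\mathbb Q}}
\newcommand\Z{{\mathbb Z}}
\newcommand\D{{\mathbb D}}
\newcommand\bP{{\mathbb P}}
\newcommand\cS{{\mathcal S}}
\newcommand\cU{{\mathcal U}}
\newcommand\cG{{\mathcal G}}
\newcommand\p{{\mathbf p}}
\newcommand\ssm{{\smallsetminus}}
\newcommand\df[1]{\textbf{\textit{#1}}}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\begin{document}

\title{\bf Rational Maps\\ with Several Periodic Critical Orbits:\\
Irreducibility for Large Periods}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider rational maps of degree $d\ge 4$ with $k$ marked critical points
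which lie in distinct cycles of prescribed periods. We prove that the moduli
space of such maps is irreducible whenever $k\le 2d-4$ and the periods all
exceed a constant depending only on $d$. The proof uses Galois conjugation to
move two given components into a small open set near a degenerate map, and
then shows that only one component can enter this set. The one-dimensional
case $k=2d-3$ is not settled here.
\end{abstract}

\noindent{\bf Keywords:} periodic critical points, irreducibility, degenerate
rational maps, bifurcation measure.
\smallskip

\noindent{\bf Mathematics Subject Classification (2020):} 37F10, 37F46, 37P45.

\section{Introduction}\label{s-in}

Fix a degree $d$ and a list of periods $\p=(p_1,\ldots,p_k)$. Our subject is
the algebraic variety $\cS_\p$ of conjugacy classes of tuples
$$ (f,\,c_1,\,\ldots,\,c_k)\,, $$
where $f$ is a complex rational map of degree $d$, each \df{marked critical
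point} $c_i$ has period exactly $p_i$, and the $k$ cycles are distinct. The
other $2d-2-k$ critical points are called \df{free}. These varieties play the
role for rational maps that the curves $\cS_p$ of \cite{BKM} play for cubic
polynomials. The irreducibility of $\cS_p$, left as a conjecture in that paper,
was proved by Arfeux and Kiwi \cite{AK}. We will prove the irreducibility of
$\cS_\p$ in every degree $d\ge 4$, provided that the periods are large and at
least two critical points are free.
\smallskip

The paper is arranged as follows. Section~\ref{s-loci} gives the precise
statement. Section~\ref{s-dense} shows that components with large periods
cannot stay in a fixed proper subvariety. Section~\ref{s-gal} combines this
with arithmetic equidistribution, reducing the problem to the construction of
an open set $\Omega$ which meets only one component. Section~\ref{s-hole}
describes the boundary curves along which a component degenerates to maps of
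degree $d-1$. Section~\ref{s-trap} constructs $\Omega$, and shows that any
component which meets it has such a boundary curve. Section~\ref{s-break}
simplifies this curve step by step, and Section~\ref{s-cen} finishes the proof
by reaching one standard boundary point.

\section{Periodic Critical Loci.}\label{s-loci}

\begin{theo}\label{t-main}
For each $d\ge 4$ there is a constant $p_0(d)$ with the following property.
If $1\le k\le 2d-4$ and $p_1,\ldots,p_k\ge p_0(d)$, then $\cS_\p$ is a
non-empty irreducible variety of dimension $2d-2-k$.
\end{theo}

\begin{rem}[{\bf Earlier Work}]
Milnor raised the irreducibility question for quadratic rational maps in
\cite{M2}, and for cubic polynomials in \cite{M3}. Besides \cite{AK}, there
are results for one prefixed critical point, by Buff, Epstein and Koch
\cite{BEK} in these two families, and by Patra \cite{P} for polynomials of
prime degree. Ramadas \cite{R} showed that the quadratic rational curve of
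period $p$ is irreducible if the corresponding Gleason polynomial is
irreducible over $\Q$. Bartholdi \cite{Ba} proved a topological analogue for
bicritical branched coverings. We know of no published result of this kind for
several periodic critical points of a general rational map.
\end{rem}

\begin{rem}[{\bf Cases Not Covered}]
For $k=2d-2$ the variety $\cS_\p$ is a finite set. Thus the only value of $k$
left open is $2d-3$, where $\cS_\p$ is a curve. We also prove nothing about
irreducibility for small periods or for $d\le 3$, and our argument gives no
effective value for $p_0(d)$.
\end{rem}

It is easier to work with all of the critical points labeled. Let $M$ be the
variety of tuples $(f,c_1,\ldots,c_{2d-2})$, where the $c_i$ list the critical
points with multiplicity, \df{normalized} by the condition
$(c_1,c_2,c_3)=(0,1,\infty)$. It is defined over $\Q$ and has dimension
$2d-2$. It is irreducible by Clebsch's theorem on simple branched
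coverings.\footnote{The labels cause no difficulty. For the monodromy sequence
$(12),(12),(13),(13),\ldots,(1d),(1d)$, a half twist or its cube interchanges
any two adjacent critical values and leaves the sequence unchanged.}
Given $S\subset\{1,\ldots,2d-2\}$ and $\p=(p_i)_{i\in S}$, let
$$ V_S(\p)~\subset~M $$
be the set where the points $c_i$ with $i\in S$ have periods exactly $p_i$ and
lie in distinct cycles. A superattracting periodic point is a simple fixed
point of every iterate which fixes it. Hence exact periods, and coincidences
between the cycles, are locally constant on the variety defined by the
equations $f^{\circ p_i}(c_i)=c_i$. Therefore $V_S(\p)$ is a union of connected
components of this variety.

In the next lemma, a family is either normalized or invariant under
conjugation, and its dimension is counted modulo conjugation.

\begin{lem}\label{l-montel}
Let $X$ be an irreducible algebraic family, of dimension $r\ge1$, of maps of
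some degree $\ge 2$ with labeled critical points.
\begin{itemize}
\item[{\bf(a)}] Suppose that the critical point $c$ is not persistently
preperiodic on $X$. Given a non-empty Zariski open subset, for every large
prime $q$ this subset contains a map for which $c$ has period $q$.
Furthermore, for every large $q$, the maps for which $c$ lands on a repelling
cycle of period $q$ are Zariski dense.
\item[{\bf(b)}] If $X$ contains no flexible Latt\`es map, then at least $r$
critical points are not persistently preperiodic.
\end{itemize}
\end{lem}

{\bf Proof.} Recall that $c$ is \df{active} at a parameter if the functions
$f^{\circ n}(c)$ do not form a normal family near it. By Dujardin and Favre
\cite{DF}, the hypothesis of (a) implies that every non-empty Zariski open set
contains active parameters. These parameters form the support of a current
with continuous potentials, namely the limit of the normalized pull-backs of
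the spherical area form by the functions $f^{\circ n}(c)$. Hence they are not
locally contained in a proper analytic set, and no subsequence of these
functions is normal near one of them.

At an active parameter $c$ is not periodic, so it has three distinct preimages
under some iterate $f^{\circ n}$. We may assume that they move holomorphically.
By Montel's Theorem, for every large $q$ the point $f^{\circ (q-n)}(c)$ hits
one of them at a nearby parameter. Then $c$ has period $q$, if $q$ is prime.
The same argument with three points of a repelling cycle completes the proof
of (a).

If (b) were false, we could use (a) to make the remaining critical points
preperiodic one at a time, losing one dimension at each step. The result would
be a positive dimensional family of postcritically finite maps, contrary to
Thurston's rigidity theorem. (See \cite{DH}, \cite{Mc}.)\qed
\medskip

Since $V_S(\p)$ is locally defined by $|S|$ equations, we obtain the following.

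\begin{coro}\label{c-dim}
If $S\ne\emptyset$, then every irreducible component $X$ of $V_S(\p)$ has
dimension $r=2d-2-|S|$, and no $c_j$ with $j\notin S$ is persistently
preperiodic on it. The maps for which these $r$ critical points are periodic,
with distinct prime periods larger than every $p_i$, are Zariski dense in $X$
and are defined over $\overline\Q$.
\end{coro}

From now on ``component'' of a variety means irreducible component.

\section{Zariski Density of Components.}\label{s-dense}

\begin{theo}\label{t-dense}
Suppose that $|S|\le 2d-3$, and let $U\subsetneq M$ be a closed subvariety. If
all of the periods $p_i$ are large enough, then no component of $V_S(\p)$ is
contained in $U$.
\end{theo}

This is a statement of dynamical Andr\'e--Oort type. (Compare \cite{JX}, and
the recent preprints \cite{DM}, \cite{DAO}.) The presence of a free critical
point allows a direct proof, based on two lemmas about intersection numbers.
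(For the limiting intersection numbers and the use of Siu's inequality,
compare \cite{GV}, \cite{YZ}.)
\smallskip

Let $A$ be a very ample class on the closure of $M$ in
$\bP^{2d+1}\times(\bP^1)^{2d-2}$. Let $H_{i,n}$ be the pull-back of
$\mathcal O(1)$ by the function $f^{\circ n}(c_i):M\to\bP^1$. It is a nef class
on any compactification of $M$ to which this function extends. Applying the
numerator and denominator of $f$ to homogeneous coordinates of
$f^{\circ n}(c_i)$, we see that
$$ H_{i,n+1}~=~d\,H_{i,n}+\mathcal O_{\bP^{2d+1}}(1)-E\,, $$
where $E$ is an effective divisor bounded by the divisor of the resultant.
Therefore the limit $L_i=\lim d^{-n}H_{i,n}$ makes sense in intersection
numbers. More precisely, there is a constant $C$ such that
\begin{equation}\label{e-lim}
\big|(H_{i,n}-d^nL_i)\cdot\Pi\cdot U\big|~\le~C\;A\cdot\Pi\cdot U
\end{equation}
for every $n$, every irreducible $U\subset M$ of dimension $u\ge1$, and every
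product $\Pi$ of $u-1$ factors, each of which is nef or is some $L_j$.
Set $L=\sum_{i\in S}L_i$, and let $\nu(U)$ be the largest $j\le\dim U$ with
$$ L^j\cdot A^{\dim U-j}\cdot U~>~0\,. $$
By the case $n=0$ of (\ref{e-lim}), this number is positive for every smaller
$j$ also.

\begin{lem}\label{l-drop}
Let $U$ be irreducible, and suppose that some $c_i$ with $i\in S$ is not
persistently preperiodic on $U$, but is periodic on an irreducible
hypersurface $Y\subset U$. Then $\nu(Y)<\nu(U)$.
\end{lem}

{\bf Proof.} Let $q$ be the period on $Y$. In a coordinate centered at $c_i$
we have
\begin{equation}\label{e-ret}
f^{\circ q}(z)~=~w+z^2\sigma(z)\,,
\end{equation}
where $\sigma$ is holomorphic and $w$ vanishes on $Y$. The points
$z_a=f^{\circ aq}(0)$ are divisible by $w$, and it follows inductively that
$z_{a+1}-z_a$ is divisible by $w^{a+1}$. Thus the equation $z_{a+1}=z_a$,
which does not hold identically, defines an effective divisor in the class
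$H_{i,aq}+H_{i,aq+q}$ containing $Y$ with multiplicity greater than $a$.

Suppose that $\nu(U)\le j<u=\dim U$, and let $\Pi=L^jA^{u-1-j}$. Then
$L_i\cdot\Pi\cdot U=0$, so (\ref{e-lim}) yields
$$ a\;\Pi\cdot Y~\le~2\,C\;A\cdot\Pi\cdot U\qquad\text{for every } a\,. $$
Hence $\Pi\cdot Y=0$, as required.\qed
\medskip

In particular, using Lemma~\ref{l-montel}(a): {\it if $\dim U\ge 1$ and
$\nu(U)=0$, then every $c_i$ with $i\in S$ is persistently preperiodic on $U$.}

\begin{lem}\label{l-siu}
Suppose that $r=2d-2-|S|\ge1$. If an irreducible variety $U$ of dimension
$u=r+m$ contains a Zariski dense union of components of varieties $V_S(\p)$,
then $\nu(U)\le m$.
\end{lem}

{\bf Proof.} Choose a very general linear projection from $U$ to $\bP^{r-1}$,
and let $B$ be the pull-back of $\mathcal O(1)$, a nef class on a blow-up. If
$\nu(U)>m$, then
$$ (L+B)^u\cdot U~\ge~L^{m+1}B^{r-1}\cdot U~=~L^{m+1}A^{r-1}\cdot U~>~0\,. $$
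Thus the nef classes $D_n=B+d^{-n}\sum_{i\in S}H_{i,n}$ have $D_n^u\cdot U$
bounded away from zero for large $n$, while $D_n^{u-1}\cdot A\cdot U$ is
bounded. By Siu's inequality \cite[Theorem 2.2.15]{La}, there is a fixed
$\alpha>0$ so that $D_n-\alpha A$ is big on $U$ for all large $n$. Hence
$D_n\cdot\Gamma\ge\alpha\,A\cdot\Gamma$ for every curve $\Gamma$ not contained
in a proper subvariety depending on $n$.

Now the given components are covered, outside the base locus, by curves
$\Gamma$ lying in fibers of the projection. For these curves
$B\cdot\Gamma=L_i\cdot\Gamma=0$, so
$D_n\cdot\Gamma\le |S|\,C\,d^{-n}A\cdot\Gamma$ by (\ref{e-lim}). For large
$n$ this is a contradiction.\qed
\medskip

{\bf Proof of Theorem \ref{t-dense}.} We use induction on $|S|$, the case
$S=\emptyset$ being clear. Suppose that $U$ contains a sequence of components
whose periods all tend to infinity. Replace $U$ by a minimal closed set
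containing infinitely many of them. Then $U$ is irreducible, of dimension
$r+m>r$, and $\nu(U)\le m$ by Lemma~\ref{l-siu}. Fix one of these components
$X\subset U$, with periods so large that the induction hypothesis applies to
every proper subset of $S$.
\smallskip

{\bf Step 1.} For irreducible $Y\supsetneq X$, let $I(Y)$ be the set of
$i\in S$ for which the equation $f^{\circ p_i}(c_i)=c_i$ does not hold
identically on $Y$. This set is non-empty. For $i\in I(Y)$, the point $c_i$ is
not persistently preperiodic on $Y$. Indeed, near a general point of $X$ we
have (\ref{e-ret}) with $q=p_i$ and $\sigma(0)\neq0$. For small $w\ne0$ the
sequence $z_a$ then converges, and its consecutive terms are distinct.

Starting from $U$, we can therefore apply Lemma~\ref{l-drop} $m-1$ times, each
time imposing one of these equations and keeping a component which contains
$X$. We obtain
$$ X\subset Y\subset U\qquad\text{with}\qquad\dim Y=r+1\,,\quad \nu(Y)\le1\,.$$
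The set $I=I(Y)$ has at least two elements. For if $I=\{i\}$, then $Y$ would
be a component of $V_{S\ssm\{i\}}$ contained in $U$. One more application of
Lemma~\ref{l-drop}, and of the statement following it, gives:
\begin{itemize}
\item[$(*)$] {\it At any point of $Y$ where some $c_i$ with $i\in I$ is
periodic, every $c_j$ with $j\in S$ has finite orbit.}
\end{itemize}

{\bf Step 2.} Choose $x\in X$ as in Corollary~\ref{c-dim}, lying on no other
component of the hypersurfaces $f^{\circ p_i}(c_i)=c_i$ of $Y$, for $i\in I$.
Keeping the $r$ critical points outside $S$ periodic, we obtain an irreducible
curve $\Lambda\subset Y$ through $x$, not contained in $X$. Keeping all but one
of them periodic, we obtain an irreducible surface $\Sigma$ with
$\Lambda\subset\Sigma\subset Y$.

Replace $\Lambda\subset\Sigma$ by irreducible finite covers, unramified at a
chosen lift of $x$, on which the cycles with $i\in I$ can be followed. Their
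multipliers $\rho_i$ are regular functions. Near $x$ they vanish only over
$X$, so they are non-constant on $\Lambda$. Hence the set
$\{\max_I|\rho_i|<1\}\subset\Lambda$ has infinitely many boundary points.
Thus there are $i\ne j$ in $I$, and infinitely many $b\in\Lambda$, with
$$ |\rho_i(b)|=1\qquad\text{and}\qquad 0<|\rho_j(b)|\le 1\,. $$

We claim that no $b'\in\Sigma$ near such a point $b$ can satisfy
$|\rho_i(b')|=1$ and $|\rho_j(b')|<1$. Near $b$, the critical points outside
$I$ are attracted to their own cycles. At $b'$ there is an indifferent cycle
with non-constant multiplier, so by \cite{MSS} some critical point is active
on a holomorphic disk through $b'$. Its index must belong to $I$. As in
Lemma~\ref{l-montel}, it is periodic at parameters arbitrarily close to $b'$.
By $(*)$, at these parameters the $j$-th cycle attracts no infinite critical
orbit. Since $0<|\rho_j|<1$, this contradicts Fatou's theorem
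\cite[\S8]{M1}.
\smallskip

{\bf Step 3.} It follows that, on an irreducible curve through $b$ in the
fiber of $\rho_i$, the function $|\rho_j|$ has a non-zero local minimum at
$b$. So $\rho_j$ is constant on this curve. Thus the map
$(\rho_i,\rho_j):\Sigma\to\C^2$ contracts infinitely many curves, and cannot be
dominant. Through a point near $x$, not over $X$, there is therefore an
irreducible closed curve $\Gamma\subset\Sigma$ along which two distinct cycles
are attracting, with constant non-zero multipliers.

By Fatou's theorem, every map in $\Gamma$ has two critical points with
infinite orbit. At most one of them has index outside $I$. Hence some $c_l$
with $l\in I$ is not persistently preperiodic on $\Gamma$. By
Lemma~\ref{l-montel}(a) it is periodic at some point of $\Gamma$. At that
point, by $(*)$, at most one critical orbit is infinite. This contradiction
completes the proof.\qed

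\section{Galois Conjugation.}\label{s-gal}

From now until the end of \S\ref{s-cen} we set
$$ k=2d-4\,,\qquad e=d-1\ge3\,,\qquad V(\p)=V_{\{1,\ldots,k\}}(\p)\,. $$
Thus the components of $V(\p)$ are surfaces, and a map of degree $e$ has
exactly $k$ critical points.

Let $\mu$ be the \df{bifurcation measure} on $M$, normalized to have mass one.
It is the top exterior power of a current with continuous potentials, so it
gives no mass to hypersurfaces. (See \cite{BB}.) A sequence in an irreducible
variety is \df{generic} if every subsequence is Zariski dense. We need two
known results.

\begin{theo}\label{t-quote}
{\bf(a)} Every map whose critical points are all strictly preperiodic belongs
to the support of $\mu$.

{\bf(b)} For a generic sequence of postcritically finite points in
$M(\overline\Q)$, the uniform measures on their
${\rm Gal}(\overline\Q/\Q)$-orbits converge weakly to $\mu$. For a generic
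sequence in $M\times M$ of pairs of such points, they converge to
$\mu\times\mu$.
\end{theo}

Part (a) is due to Buff and Epstein \cite{BE}. (See \cite{BG} for the Latt\`es
case.) Part (b) is the equidistribution theorem of Yuan and Zhang
\cite[Theorem 6.2.3]{YZ} and Gauthier \cite[Theorem 3]{G}, applied to the
family $f$ with marked points $c_i$, and to the family $f\times f'$ with marked
points $(c_i,c_i')$.

\begin{lem}\label{l-gal}
Let $\Omega\subset M$ be open, in the usual topology, with $\mu(\Omega)>0$.
Suppose that at most one component of $V(\p)$ meets $\Omega$ whenever all of
the periods are large. Then $V(\p)$ has at most one component whenever all of
the periods are large.
\end{lem}

{\bf Proof.} Otherwise there are components $X_a\ne X'_a$ of varieties
$V_a=V(\p^{(a)})$, where all of the periods tend to infinity with $a$. By
Theorem~\ref{t-dense} and Corollary~\ref{c-dim}, any sequence of components of
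the $V_a$ contains a generic sequence of postcritically finite points. The
proportion of their conjugates lying in $\Omega$ has lower limit at least
$\mu(\Omega)$. Hence, for large $a$, every component of $V_a$ is conjugate to
the unique one which meets $\Omega$, and the number of components is at most
$2/\mu(\Omega)$.

It follows that the $X_a$ cannot lie in hypersurface sections of $M$ of bounded
degree, even along a subsequence. For then, multiplying conjugate equations,
we would find sections of bounded degree containing the entire $V_a$. A limit
of their normalized equations would vanish on the support of $\mu$, which is
impossible.

Now let $\Phi(x,x')$ be a bihomogeneous form which does not vanish identically
on $M\times M$. By Theorem~\ref{t-dense}, for large $a$ there is an
$x'\in X'_a$ such that $\Phi(\cdot,x')$ does not vanish identically on $M$. By
the last paragraph, it does not vanish identically on $X_a$. We can therefore
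choose a generic sequence of postcritically finite pairs
$(x_a,x'_a)\in X_a\times X'_a$. For large $a$, some Galois automorphism carries
this pair into $\Omega\times\Omega$. It carries $X_a$ and $X'_a$ to two
distinct components which both meet $\Omega$, contrary to hypothesis.\qed

\section{Maps with a Hole.}\label{s-hole}

To verify the hypothesis of Lemma~\ref{l-gal}, we will let the maps degenerate
and then connect the resulting boundary points. (This general strategy is
familiar from Harris's work on the Severi problem \cite{H}.)

A point $F\in\bP^{2d+1}$ is a pair of binary forms of degree $d$. If they have
exactly one common zero $h$, counted with multiplicity, then canceling it
leaves a map $g$ of degree $e$. We write $F=(g,h)$, and call $h$ the
\df{hole}. (Compare DeMarco \cite{De}.) These points, together with the maps
of degree $d$, form a Zariski open set $R\subset\bP^{2d+1}$. As $f$ tends to
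$(g,h)$, it converges to $g$ locally uniformly away from $h$. Two critical
points tend to $h$, and the others tend to the critical points of $g$.

Choose coordinates in the source and target so that $h$ and $g(h)$ are finite.
The denominator then has a simple zero at $h$. So nearby elements of $R$ can
be written, for $z$ near the hole, as
\begin{equation}\label{e-hole}
f(z)~=~\gamma(z)+\frac{t}{z-h}\,.
\end{equation}
Here $\gamma$ is holomorphic, and $\gamma$, $h$, $t$ depend holomorphically on
$F$. The maps with a hole form the smooth hypersurface $t=0$, on which
$\gamma=g$.

Let $M^+$ be the closure of $M$ in $R\times(\bP^1)^{2d-2}$, and let $X$ be a
component of $V(\p)$. A \df{position} is a pair $j=(i,l)$ with $1\le i\le k$
and $l\in\Z/p_i$. We write $j+1$ for $(i,l+1)$, and define functions on $X$ by
$$ x_j~=~x_{i,l}~=~f^{\circ l}(c_i)\,. $$
Let $X^+$ be the closure of their graph in $M^+\times(\bP^1)^{p_1+\cdots+p_k}$.
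The \df{boundary} $\partial X=X^+\ssm X$ is the zero set of the resultant, so
it is empty or has pure dimension one. At every boundary point, and for every
$j$,
$$ \text{either}\qquad x_{j+1}=g(x_j)\qquad\text{or}\qquad x_j=h\,. $$

\begin{definition}
A \df{boundary curve} is a component $D$ of $\partial X$. A position $j$ is a
\df{break} of $D$ if the equation $x_{j+1}=g(x_j)$ does not hold identically on
$D$. In this case $x_j=h$ throughout $D$. The curve $D$ is \df{regular} if
$c_1,\ldots,c_k$ are the critical points of $g$ throughout $D$. This is so
whenever $D$ contains a point at which $c_1,\ldots,c_k$ are all different from
$h$.
\end{definition}

The following lemma lets us pass from one boundary curve to another.

\begin{lem}\label{l-corner}
Suppose that $x_j=h$ and $x_{j+1}=g(h)$ at some point of $\partial X$. Then
this point lies on a boundary curve along which $x_j=h$. It also lies on a
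boundary curve for which $j$ is not a break.
\end{lem}

{\bf Proof.} By (\ref{e-hole}), the identity
$$ (x_j-h)\,\big(x_{j+1}-\gamma(x_j)\big)~=~t $$
holds on the surface $X^+$ near the given point. Each factor on the left
vanishes at this point, and hence along a curve through it. Since $t=0$ on
these curves, they lie in $\partial X$.\qed

\section{The Trapping Region.}\label{s-trap}

\subsection*{The Base Map}

Applying Lemma~\ref{l-montel} $k$ times in degree $e$, we find a normalized
map $g_0$ whose critical points $c_1^0,\ldots,c_k^0$ land on cycles of $k$
different periods, and which has no periodic critical value. (At each stage we
discard the proper subvariety on which an earlier condition degenerates.)
These cycles are repelling, and the Julia set is the whole sphere. Let $Z$ be
the union of the $k$ disjoint critical orbits, including the critical points
themselves. Any point has at most two preimages in $Z$, counted with
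multiplicity. Since $e\ge 3$, it follows that
$$ g_0(\bP^1\ssm Z)~=~\bP^1\,. $$

Choose $\ell$ and $q$ so that each $\beta_i=g_0^{\circ\ell}(c_i^0)$ is fixed by
$g_0^{\circ q}$. Choose $h_0\notin Z$ with $g_0(h_0)=\beta_1$, and set
$F_0=(g_0,h_0)$. For $F$ near $F_0$, write $f$ for the associated map of degree
$d$ or $e$. The point $\beta_i$ continues to a fixed point of $f^{\circ q}$,
with multiplier $\lambda_i$ and linearizing coordinate $\kappa_i$ depending
holomorphically on $F$. Define
$$ \chi_i(F)~=~\kappa_i\big(f^{\circ\ell}(c_i)\big)\,,\qquad 1\le i\le k\,. $$
By the transversality theorem for strictly preperiodic critical points
(\cite{BE}, \cite{LSS}), the functions $\chi=(\chi_1,\ldots,\chi_k)$ are local
coordinates for normalized maps of degree $e$ near $g_0$. Hence $(\chi,h,t)$
are local coordinates for normalized elements of $R$ near $F_0$. The last two
critical points are the solutions of $\gamma'(z)(z-h)^2=t$ near $h$, so
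labeling them amounts to choosing $\tau=\sqrt t$. Thus $(\chi,h,\tau)$ are
local coordinates on $M^+$. For a small $\delta$, to be chosen later, set
$$ \cU=\{|\chi_i|<\delta,~|h-h_0|<\delta,~|\tau|<\delta\}\subset M^+\,,\qquad
\cG=\{g~;~|\chi_i|<\delta\}\,. $$

For each $i$ and each residue class modulo $q$, choose once and for all a point
$w$ very close to $\beta_i$, with $g_0^{\circ b}(w)=c_i^0$ for some $b$ in this
class. Its orbit avoids $h_0$, and meets no critical point except at time $b$.
So $w$ continues holomorphically to a point $w(F)$ with
$f^{\circ b}(w(F))=c_i$. Given a large period $p_i$, write $p_i=\ell+aq+b$, and
consider the \df{standard equation}
\begin{equation}\label{e-std}
\chi_i~=~\psi_i\,,\qquad\text{where}\qquad
\psi_i(F)~=~\lambda_i^{-a}\,\kappa_i\big(w(F)\big)\,.
\end{equation}
As $p_i\to\infty$, the function $\psi_i$ and its derivatives tend to zero on a
fixed neighborhood of $F_0$. If (\ref{e-std}) holds, then $c_i$ has period
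exactly $p_i$, and its cycle contains no other critical point and stays away
from $h_0$. Furthermore, $f^{\circ(p_i-\ell)}$ is then locally univalent at
$f^{\circ\ell}(c_i)$. Hence {\it near any of its solutions, Equation
$(\ref{e-std})$ is equivalent to $f^{\circ p_i}(c_i)=c_i$.}

\subsection*{Choice of Constants}

Distances are measured in the spherical metric. None of the following choices
depends on $\p$ or on $X$.

Fix $s$ with $e^s\ge 2k$, and a compact set $K\subset\bP^1\ssm Z$ with
$g_0(K)=\bP^1$. Choose $\eta>0$ so that the $e^s$ preimages under
$g_0^{\circ s}$ of any point of $K$ have mutual distances greater than
$20\,\eta$.

Let $\pi:\D\to\bP^1\ssm Z$ be the universal covering, with $\pi(0)=h_0$. A
\df{branch of depth} $a$ is a holomorphic map $\varphi:\D\to\bP^1$ with
$g_0^{\circ a}\circ\varphi=\pi$. There are $e^a$ such branches. Their graphs are
disjoint, and each maps onto $\bP^1\ssm g_0^{-a}(Z)$. Choose a disk
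$\Delta\Subset\D$ centered at zero, so large that
$\varphi(\Delta)\supset g_0^{-s}(K)$ for every branch of depth $s$. Since
$g_0\circ\pi$ is locally univalent, every small enough $\epsilon<\eta$ has the
following property.
\begin{itemize}
\item[$(**)$] {\it For every branch $\varphi$ of depth $s$ and every
$\zeta\in g_0^{-s}(K)$, there is a closed topological disk $B\subset\Delta$
such that $\varphi(B)$ lies within $\eta$ of $\zeta$, and such that
$g_0\circ\pi$ maps $B$ homeomorphically onto the disk of radius $3\epsilon$
about $g_0^{\circ(s+1)}(\zeta)$.}
\end{itemize}
We also require that $10(k+3)\epsilon$ be less than the distance between any
two points of $Z$, and less than the distance from $Z$ to $\pi(\Delta)$. The
disk of radius $(k+3)\epsilon$ about $\beta_i$ should lie well inside the
domain of $\kappa_i$.

The map $g_0$ is expanding in its orbifold metric \cite[\S19]{M1}. So, taking
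$\epsilon$ small enough, we can choose $m>s$ such that every connected
component of the preimage under $g_0^{\circ m}$ of a disk of radius $3\epsilon$
has diameter less than $\epsilon/2$, and such that
\begin{equation}\label{e-sum}
\sum_{a\ge m}~\max_{{\rm depth}(\varphi)=a}{\rm diam}\,\varphi(\Delta)~<~
\epsilon/4\,.
\end{equation}

\begin{definition}
A path in $\partial X$ is \df{admissible} if $g$ stays in $\cG$, if the path
traced by $h$ lifts under $\pi$ to a path $\tilde h$ in $\Delta$, and if it
consists of finitely many arcs (possibly constant) in regular boundary curves
$D_1,D_2,\ldots$, where every break of $D_{a+1}$ is a break of $D_a$.
\end{definition}

The next lemma is the source of all uniformity in the periods.

\begin{lem}\label{l-osc}
If $\delta$ is small enough, then the set $E_j$ traced out by $x_j$ along a
path in $X^+$ has diameter at most $\epsilon$ in each of the following cases.
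\begin{itemize}
\item[{\bf(a)}] The path lies over $\cU$.
\item[{\bf(b)}] The path is admissible, and none of $j,\,j+1,\ldots,j+m-1$ is a
break of $D_1$.
\item[{\bf(c)}] The path lies in a regular boundary curve, with $g\in\cG$, and
the cycle containing $j$ has no break.
\end{itemize}
\end{lem}

{\bf Proof.} We write $o(1)$ for quantities which tend to zero with $\delta$,
independently of $\p$ and of the path. Let $j=(i,l)$ with $1\le l\le p_i$. The
proof is by downward induction on $l$, for all paths at once.

In Case (a), each $x_j$ is within $o(1)$ of $h_0$, or else $x_{j+1}$ is within
$o(1)$ of $g_0(x_j)$. Since $g_0(h_0)\in Z$, it follows that for $a\le m$ the
connected set $g_0^{\circ a}(E_j)$ lies within $o(1)$ of $E_{j+a}\cup Z$.
As $Z$ is finite,
\begin{equation}\label{e-diam}
{\rm diam}\,g_0^{\circ a}(E_j)~\le~{\rm diam}\,E_{j+a}+o(1)\,.
\end{equation}
This inequality also holds in Cases (b) and (c), where
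$g^{\circ a}(x_j)=x_{j+a}$. If $l>p_i-m$, take $a=p_i-l$. Since $c_i$ moves by
$o(1)$, we get ${\rm diam}\,E_j=o(1)$. Otherwise take $a=m$. By the choice of
$m$,
\begin{equation}\label{e-half}
{\rm diam}\,E_{j+m}\le\epsilon\qquad\Longrightarrow\qquad
{\rm diam}\,E_j<\epsilon/2\,.
\end{equation}
This proves (a) and (c).

In Case (b), let $a\ge m$ be the least integer such that $j+a$ is a break of
the current curve, with $a=\infty$ if there is none. This number can only
increase along the path. On an interval where it has a constant value $a<2m$,
we have $g^{\circ a}(x_j)=h$. By continuity, $x_j$ then stays within $o(1)$ of
$\varphi(\tilde h)$ for a single branch $\varphi$ of depth $a$. By
(\ref{e-sum}), these intervals together contribute at most $\epsilon/4+o(1)$
to the diameter. On the remaining interval $a\ge2m$, so the induction
hypothesis applies to $j+m$. By (\ref{e-half}), this interval contributes less
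than $\epsilon/2$.\qed
\medskip

Fix such a $\delta$. We take it so small that $h\in\pi(\Delta)$ throughout
$\cU$, and that, along any admissible path, a continuous solution of
$g^{\circ s}(z)=h$ stays within $\epsilon$ of $\varphi(\tilde h)$ for a single
branch of depth $s$. Since $|\lambda_i|>1$, we can then choose $N\ge 6m$ so
that, on $\cU$ and on $\cG$,
\begin{equation}\label{e-margin}
{\rm dist}\big(f^{\circ l}(c_i),\,g_0^{\circ l}(c_i^0)\big)\le(k+3)\epsilon
\quad\text{for } 0\le l\le N\qquad\Longrightarrow\qquad|\chi_i|<\delta/2\,.
\end{equation}
From now on the periods are larger than $N+2m$, and so large that
$|\psi_i|<\delta/2$ and that $\psi=(\psi_1,\ldots,\psi_k)$ is a contraction in
the variables $\chi$.

\begin{definition}
The \df{trapping region} $\Omega$ is the open set of maps $f\in\cU\cap M$ such
that $f^{\circ l}(c_i)$ has distance less than $\epsilon$ from
$g_0^{\circ l}(c_i^0)$, for all $i\le k$ and $0\le l\le N+m$.
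\end{definition}

\begin{lem}\label{l-mass}
The trapping region has measure $\mu(\Omega)>0$.
\end{lem}

{\bf Proof.} Since $\Omega$ contains every point of $M$ close to $F_0$, it is
enough by Theorem~\ref{t-quote}(a) to approximate $F_0$ by maps whose critical
points are strictly preperiodic. On the surface $\chi=0$, let $u_+$ and $u_-$
be the $\kappa_1$-coordinates of the last two critical values. By
(\ref{e-hole}),
$$ u_\pm~=~\alpha\,(h-h_0)\,\pm\,\alpha'\tau~+~(\text{higher order terms})
\qquad\text{with}\quad\alpha\alpha'\ne0\,, $$
so $(u_+,u_-)$ are local coordinates. Let $w$ be one of the chosen iterated
preimages of $c_1$. For large $a$, the equations $u_+=0$ and
$u_-=\lambda_1^{-a}\kappa_1(w)$ have a solution, which tends to $F_0$ as
$a\to\infty$. It has $\tau\ne0$ since $u_+\ne u_-$, and all of its critical
points land on repelling cycles.\qed

\begin{lem}\label{l-reach}
If $X$ meets $\Omega$, then $\partial X$ contains a point over $\cU$ at which
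$x_{i,l}$ is within $2\epsilon$ of $g_0^{\circ l}(c_i^0)$, for all $i$ and for
$0\le l\le N+m$.
\end{lem}

{\bf Proof.} Start with a point of $X\cap\Omega$. Let $Y$ be its connected
component in the part of $X^+$ over $\cU$ on which $h$ keeps its initial value.
By Lemma~\ref{l-osc}(a), the stated inequalities hold throughout $Y$. In
particular these points $x_{i,l}$ avoid the hole, and (\ref{e-margin}) gives
$|\chi_i|<\delta/2$. Hence $\tau$ maps $Y$ properly to the disk
$|\tau|<\delta$.

Since $X$ is a surface, the initial point lies on an irreducible analytic
component of $Y$ of positive dimension. If $\tau$ were constant on it, it would
be a compact analytic subset of the polydisk $\cU$, which is impossible. So by
properness $\tau$ takes every value in the disk, including zero.\qed

\section{Removing the Breaks.}\label{s-break}

Assume that $X$ meets $\Omega$, and consider admissible paths which start at
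the point given by Lemma~\ref{l-reach}. Every boundary curve through this point
is regular, and has no break $(i,l)$ with $0\le l\le N+m$. Hence, by
Lemma~\ref{l-osc}(b) and (\ref{e-margin}), along every such path we have
\begin{equation}\label{e-stay}
{\rm dist}\big(x_{i,l},\,g_0^{\circ l}(c_i^0)\big)\le3\epsilon\quad
\text{for }0\le l\le N\,,\qquad\text{and}\qquad|\chi_i|<\delta/2\,.
\end{equation}

\begin{theo}\label{t-break}
One of these paths ends on a boundary curve without breaks.
\end{theo}

We will remove the break which precedes the longest unbroken stretch of orbit.
(Compare the use of the maximal return time in \cite{AK}.) Suppose that a path
ends on a curve $D$ which has a break. Consider pairs consisting of a point of
the normalization of $D$ with $g\in\cG$, together with a lift
$\tilde h\in\Delta$ of $h$. Let $W$ be a connected component of this Riemann
surface containing the end of the path. The path can be extended admissibly to
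any point of $W$. Thus (\ref{e-stay}) holds on $W$, and $\tilde h:W\to\Delta$
is proper.

This map is not constant. For otherwise $W$ would be compact, so $g$ would be
constant. The $x_j$ would then be constant also, since each is an iterated
preimage of $h$ or of a critical point. Therefore $W$ is a finite branched
covering of $\Delta$.

Choose a break $j$ for which the distance $n$ to the next break in its cycle is
as large as possible. (This next break may be $j$ itself.) Then $n>N$. Set
$$ z_u~=~x_{j+n-u}\quad\text{for}\quad 0\le u<n\,,\qquad\text{so that}\qquad
g:~z_{n-1}\mapsto\cdots\mapsto z_1\mapsto z_0=h\,. $$
By Lemma~\ref{l-osc}(b),
\begin{equation}\label{e-still}
z_u \text{ varies by at most $\epsilon$ on $W$, for } m\le u<n\,.
\end{equation}
Call a point of $W$ a \df{closing point} if $g(h)=z_{n-1}$. At such a point $h$
is periodic, and we can regard $u$ as an integer modulo $n$.

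\begin{lem}\label{l-close}
There are $e^s$ closing points at which the values of $z_s$ have mutual
distances greater than $16\,\epsilon$.
\end{lem}

{\bf Proof.} Throughout $W$, the point $z_s$ is within $\epsilon$ of
$\varphi(\tilde h)$ for one branch $\varphi$ of depth $s$. Let $y$ be one of
the values of $z_{n-1}$. Choose a preimage of $y$ in $K$, and let $\zeta$ be
any one of its $e^s$ preimages under $g_0^{\circ s}$. Let $B$ be the disk given
by $(**)$. Over $\partial B$, the point $g_0(h)$ winds around $y$ at distance
$3\epsilon$. On the other hand $z_{n-1}$ is within $\epsilon$ of $y$, and (as
$\delta$ is small) $g(h)$ is within $\epsilon$ of $g_0(h)$. By the argument
principle there is a closing point over $B$. There $z_s$ is within
$\eta+\epsilon$ of $\zeta$. Since the points $\zeta$ are more than $20\,\eta$
apart, the conclusion follows.\qed

\begin{lem}\label{l-acc}
At one of these closing points, the equation $x_{j'}=h$ holds only when $j'$ is
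a break of $D$.
\end{lem}

{\bf Proof.} Suppose that $x_{j'}=h$ at a closing point, where $j'$ is not a
break. If the cycle containing $j'$ has a break, then $g^{\circ a}(h)=h$ for
some $0<a<n$, by the maximality of $n$. Thus there are only two possibilities.
\smallskip

{\bf Case 1.} {\it The period of $h$ is a proper divisor of $n$.} Then some
multiple $a$ of this period either equals $n/2$, or satisfies
$n/6<a\le n/3$. Suppose that this happens at two of our closing points, with
orbits $z_u$ and $z'_u$, and with multiples $a$ and $a'$. Write $\approx$ for
an application of (\ref{e-still}). If $a=a'$, then
$z_s=z_{s+a}\approx z'_{s+a}=z'_s$. Otherwise $a+a'\le5n/6$, and
$$ z_s=z_{s+a}\approx z'_{s+a}=z'_{s+a+a'}\approx z_{s+a+a'}=z_{s+a'}\approx
z'_{s+a'}=z'_s\,. $$
The indices used in (\ref{e-still}) lie in $[m,n)$ because $s<m<n/6$. Thus
$z_s$ and $z'_s$ are within $3\epsilon$, contradicting Lemma~\ref{l-close}. So
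Case 1 occurs at most once.
\smallskip

{\bf Case 2.} {\it The point $h$ has period exactly $n$, and lies on the orbit
of some $c_i$ whose cycle has no break.} Suppose that this happens at three of
our closing points, with the same $i$. The period of $c_i$ is constant on $D$,
so it equals $n$. Let $\omega_u$, for $u\in\Z/n$, be the value of
$g^{\circ u}(c_i)$ at one point of $W$. By Lemma~\ref{l-osc}(c), its value at
any other point is within $\epsilon$ of $\omega_u$.

At the three points write $h=g^{\circ r_a}(c_i)$, with $0\le r_a<n$ and
$a=1,2,3$. Since $h$ is far from $Z$, we have $r_a>N$ by (\ref{e-stay}). At the
$a$-th point, $z_u$ is within $\epsilon$ of $\omega_{r_a-u}$. Hence the $r_a$
are distinct by Lemma~\ref{l-close}, and (\ref{e-still}) gives
\begin{equation}\label{e-shift}
{\rm dist}(\omega_{r_a-u},\,\omega_{r_b-u})~\le~3\epsilon\qquad\text{for}
\quad m\le u<n\,.
\end{equation}
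If $0<r_b-r_a\le 2m$, take $u=r_a$. Together with (\ref{e-stay}), this shows
that two distinct points $c_i^0$ and $g_0^{\circ(r_b-r_a)}(c_i^0)$ of $Z$ are
within $9\epsilon$, which is false. Therefore
$$ 2m~<~|r_a-r_b|~<~n-N\qquad\text{for}\quad a\ne b\,. $$
So, for $\{a,b\}=\{1,2\}$, the residue of $u=r_3-r_a+s$ lies in $[m,n)$.
Applying (\ref{e-shift}) to $r_3$ and $r_b$, we find that $\omega_{r_a-s}$ is
within $3\epsilon$ of $\omega_{r_1+r_2-r_3-s}$. This holds for both $a=1$ and
$a=2$. Hence the values of $z_s$ at the first two points are within
$8\epsilon$, again contradicting Lemma~\ref{l-close}. So Case 2 occurs at most
twice for each $i$.
\smallskip

There are at most $k-1$ cycles without a break. Thus at most $2k-1<e^s$ closing
points have been excluded.\qed
\medskip

{\bf Proof of Theorem \ref{t-break}.} Extend the path to the closing point
given by Lemma~\ref{l-acc}. There $x_j=h$ and $x_{j+1}=g(h)$. By
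Lemma~\ref{l-corner}, this point lies on a boundary curve $D'$ for which $j$ is
not a break. By Lemma~\ref{l-acc}, every break of $D'$ is a break of $D$, and
$c_1,\ldots,c_k$ differ from $h$ at this point, so that $D'$ is regular. We
have obtained an admissible path ending on a curve with fewer breaks. The
theorem follows by induction.\qed

\section{The Standard Center.}\label{s-cen}

On a regular boundary curve without breaks, every critical point of $g$ is
periodic. By Thurston rigidity $g$ is constant, so the curve is
$\{g\}\times\bP^1$, with the hole as parameter. Call such a map $g$ a
\df{center} of $X$. Placing the hole away from the critical cycles, we see that
these cycles are distinct and have periods exactly $p_i$, just as for the
nearby maps in $X$.

Since $\psi$ is a contraction, the $k$ standard equations (\ref{e-std}) have a
unique common solution $g^*\in\cG$. It depends on $\p$, but not on $X$.

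\begin{lem}\label{l-center}
If $X$ meets $\Omega$, then $g^*$ is a center of $X$.
\end{lem}

{\bf Proof.} We will construct centers in $\cG$ for $i=0,1,\ldots,k$, such that
the $i$-th one has the following properties. It satisfies the first $i$
standard equations; and for $i'>i$ and $0\le l\le N$, the point $x_{i',l}$ is
within $(3+i)\epsilon$ of $g_0^{\circ l}(c_{i'}^0)$. Theorem~\ref{t-break} and
(\ref{e-stay}) provide the center for $i=0$.

Given the center for $i-1$, place the hole at $x_j$, where $j=(i,\,p_i-1)$. By
Lemma~\ref{l-corner}, this point lies on a boundary curve $D$ along which
$x_j=h$. No other $x_{j'}$ equals $h$ at this point, so $D$ is regular and has
no break other than $j$. Thus $h=g^{\circ(p_i-1)}(c_i)$ on $D$, and a point of
$D$ is determined by $g$ with its labeled critical points.

Let $Y$ be a connected component, through our point, of the part of the
normalization of $D$ where $g\in\cG$. For $i'<i$, the standard equation persists
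throughout $Y$, since it is locally equivalent to the periodicity of $c_{i'}$.
For $i'>i$, the points $x_{i',l}$ move by at most $\epsilon$, by
Lemma~\ref{l-osc}(c). In both cases $|\chi_{i'}|<\delta/2$. Therefore $\chi_i$
maps $Y$ properly to the disk of radius $\delta$. It is not constant, since
otherwise $Y$ would be compact and $g$ would be constant. As
$|\psi_i|<\delta/2$, the argument principle gives a point of $Y$ where
$\chi_i=\psi_i$.

At this point $g(h)=c_i=x_{j+1}$. The cycle of $c_i$ has period exactly $p_i$
and contains no other critical point, so no other $x_{j'}$ equals $h$. By
Lemma~\ref{l-corner}, the point lies on a regular boundary curve without
breaks. This is the required center.\qed
\medskip

{\bf Proof of Theorem \ref{t-main}.} The equations $\chi=\psi$ define a graph
in $\cU$ over the bidisk with coordinates $(h,\tau)$. Let $G$ be the part of
this graph where $\tau\neq0$. It is a connected smooth surface which is open in
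$V(\p)$, so it meets exactly one component. Near the point $(g^*,h_0)$, every
map in $V(\p)$ belongs to $G$. By Lemma~\ref{l-center}, any component which
meets $\Omega$ accumulates at $(g^*,h_0)$, and therefore meets $G$. Thus at most
one component meets $\Omega$. By Lemmas~\ref{l-gal} and \ref{l-mass}, the
non-empty variety $V(\p)$ is irreducible as soon as all of the periods are at
least some constant $p_0(d)$. So is its image $\cS_\p$. This settles the case of
$k=2d-4$ marked critical points.

Finally, suppose that only $k'<k$ periods are given, all at least $p_0(d)$.
Label all of the critical points, without normalizing, and consider the
components of the resulting variety. Corollary~\ref{c-dim} holds for them, with
the same proof. By Lemma~\ref{l-montel}(a) we can choose large primes
$p_{k'+1},\ldots,p_k$ successively, so that every one of these finitely many
components contains a component of $V(p_1,\ldots,p_k)$. By the case already
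proved, each of them then contains $G$. But near a point of $G$, our variety is
defined modulo conjugation by the first $k'$ standard equations, and so is
smooth. Hence it has only one component.\qed

\begin{rem}[{\bf Curves}]
The arguments of Sections~\ref{s-dense} and \ref{s-gal} apply equally well when
$k=2d-3$. Thus, to prove irreducibility of these curves for large periods, it
would suffice to find one open set of positive bifurcation measure which meets
at most one component. Our construction does not provide such a set, because
the boundary of a curve is finite and the hole is no longer free to move.
\end{rem}

\end{document}
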